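\documentclass[11pt, oneside]{amsart}
\usepackage{amssymb, amsmath, amsthm, hyperref}

\DeclareMathOperator\supp{Supp}
\DeclareMathOperator\prob{Prob}
\DeclareMathOperator\str{str}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\sgn{sgn}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm_intro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\Hl}{H^{\ell^1}}
\newcommand{\Hr}{\overline{H}{}^{\ell^1}}
\newcommand{\Cl}{C^{\ell^1}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Hyperbolic groups and reduced $\ell^1$-homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a hyperbolic group and let $n\geq 3$. We prove that every $\ell^1$-cycle of degree $n$ on $\G$ is a limit of finite cycles, so that the reduced $\ell^1$-homology of $\G$ equals $H_n(\G;\R)$. For free groups and surface groups it therefore vanishes in every degree $n\geq 3$, although their bounded cohomology is infinite-dimensional there. In the same degrees we compute the reduced $\ell^1$-homology of closed orientable $3$-manifolds, and we show that it is additive for graphs of groups with amenable edge groups. We deduce that the bounded cohomology of an acylindrically hyperbolic group is non-Hausdorff in every degree $n\geq 3$, and that the relative fundamental class of the product of two one-holed tori has zero seminorm without being $\ell^1$-invisible.
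\end{abstract}
\maketitle

Completing the real chain complex of a space or a group $X$ in the $\ell^1$-norm yields its $\ell^1$-homology $\Hl_*(X)$. The quotient $\Hr_*(X)$ by the classes of zero seminorm is the \emph{reduced} $\ell^1$-homology. We write
$$
\iota_n\colon H_n(X)\to \Hl_n(X)\ ,\qquad \overline\iota_n\colon H_n(X)\to \Hr_n(X)
$$
for the natural maps. Their kernels are understood in two opposite situations. Frigerio~\cite{Fri} proved that $\iota_n=0$ if $X$ has an amenable open cover of multiplicity at most $n$. In negative curvature, the work of Gromov~\cite{Gro} and Mineyev~\cite{Min} gives the following:

\begin{thm_intro}\label{classical}
If $\G$ is a hyperbolic group, then $\overline\iota_n\colon H_n(\G)\to \Hr_n(\G)$ is an isometric embedding for every $n\geq 2$.
\end{thm_intro}

Neither result says anything about the classes that do not come from ordinary homology. In degree two there are many of them: for a hyperbolic surface, $\Hr_2$ is infinite-dimensional~\cite{Mit}. To our knowledge, the reduced $\ell^1$-homology of the free group $F_2$ has not been determined in any degree $n\geq 3$. The dual problem was recently settled by Monod and Zhou~\cite{MZ}, who showed that the bounded cohomology $H^n_b(F_2)$ is infinite-dimensional for every $n\geq 2$. Our main result is that the answer in homology is the opposite one.

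\begin{thm_intro}\label{main:thm}
Let $\G$ be a hyperbolic group and let $n\geq 3$. Then every $\ell^1$-cycle of degree $n$ on $\G$ is a limit of finite cycles, and
$$
\overline\iota_n\colon H_n(\G)\to \Hr_n(\G)
$$
is an isometric isomorphism. In particular, if $\G$ is a free group or a surface group, then the seminorm vanishes on the whole of $\Hl_n(\G)$.
\end{thm_intro}

The usual obstacle to computing $\ell^1$-homology is the failure of excision. Our method recovers a form of excision for the reduced theory.

\begin{thm_intro}\label{graph:thm}
Let $\G$ be the fundamental group of a countable graph of countable groups, with vertex groups $\G_v$ and amenable edge groups. For every $n\geq 3$, the inclusions induce an isometric isomorphism from the $\ell^1$-direct sum of the spaces $\Hr_n(\G_v)$ onto $\Hr_n(\G)$.
\end{thm_intro}

The isometric embedding is the homological form of the main result of~\cite{BBFIPP}; the new point is surjectivity. As $F_2=\Z*\Z$ shows, additivity fails for $\Hr_2$, and it fails for $H^n_b$ for every $n\geq 2$.

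\begin{thm_intro}\label{manifold:thm}
\begin{enumerate}
\item Let $M$ be a complete connected Riemannian manifold of dimension $m\geq 3$ with pinched negative curvature. Then $\Hr_n(M)=0$ for $n>m$. The space $\Hr_m(M)$ is one-dimensional if $M$ is orientable and has finite volume, and it is zero otherwise.
\item Let $M$ be a compact connected orientable $3$-manifold with empty or toroidal boundary. Then $\Hr_n(M)=0$ for $n\geq 4$, and $\dim \Hr_3(M)$ is the number of hyperbolic pieces in the prime and torus decomposition of $M$.
\end{enumerate}
\end{thm_intro}

These computations have consequences for the unreduced theories. Let $N^n(\G)\subseteq H^n_b(\G)$ be the subspace of classes with zero seminorm. Soma~\cite{Soma1,Soma2} showed that $N^3\neq 0$ for non-abelian free groups and hyperbolic surface groups, and this was extended to acylindrically hyperbolic groups in~\cite{FFPS}. Products give groups with $N^n\neq 0$ for $n\geq 5$, but they give no example for $N^4$, or equivalently for $\Hl_3$ (see~\cite[Remark 1.1]{Fri}). Combining our method with~\cite{MZ} and~\cite{FFPS}, we obtain all degrees at once.

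\begin{thm_intro}\label{zero:thm}
Let $\G$ be a countable acylindrically hyperbolic group and let $n\geq 3$. Then $N^n(\G)$ is infinite-dimensional, and $\Hl_{n-1}(\G)$ contains non-zero classes with zero seminorm.
\end{thm_intro}

A homology class is \emph{$\ell^1$-invisible} if it is killed by $\iota_*$. L\"oh~\cite{Loeh} and Frigerio~\cite{Fri} asked whether zero seminorm implies $\ell^1$-invisibility. For manifolds with boundary there is a very simple counterexample.

\begin{thm_intro}\label{product:thm}
Let $W=\Sigma_1\times\Sigma_2$, where each $\Sigma_i$ is a compact connected oriented surface with non-empty boundary and $\chi(\Sigma_i)<0$. Then the relative simplicial volume $\|W,\partial W\|$ is zero, but the image of $[W,\partial W]$ in $\Hl_4(W,\partial W)$ is non-zero.
\end{thm_intro}

Relative simplicial volume was known to vanish for products of three manifolds with boundary, while the case of two factors was left undecided in~\cite[Proposition 3.20 and Question 3.22]{LMR}. The vanishing statement above is a quick consequence of~\cite{MZ}. The non-vanishing statement rests on Theorem~\ref{manifold:thm}.

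All these results come from one construction. Mineyev~\cite{Min} used a bicombing with triangles of bounded area to cut arbitrary simplices into small ones. We carry out such a subdivision at an arbitrary scale $R$, averaging over all the positions of the cuts. In degrees at least two the resulting chain maps are bounded \emph{independently of $R$}, and they converge strongly to the identity as $R\to\infty$.

\section{Preliminaries}\label{preliminary:sec}

\subsection*{$\ell^1$-homology and bounded cohomology}
Coefficients are real, and groups are discrete and countable. We use the following facts, for which we refer to~\cite{Gro,Loeh}.
\begin{itemize}
\item The $\ell^1$-homology and the bounded cohomology of a connected countable CW complex are naturally and isometrically isomorphic to those of its fundamental group.
\item An epimorphism with amenable kernel induces isometric isomorphisms in both theories. In particular, both vanish in positive degrees for amenable groups.
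\item The map $\iota_n$ preserves seminorms.
\item A class in ordinary homology or in $\ell^1$-homology, absolute or relative, has zero seminorm if and only if every bounded (relative) cocycle vanishes on it.
\end{itemize}

\begin{lemma}\label{cusp:lemma}
Let $V$ be a compact connected oriented manifold of dimension $m\geq 2$, with relative fundamental cycle $z$. Suppose that $\|V,\partial V\|>0$ and that the components of $\partial V$ have amenable fundamental groups. Then there are an $\ell^1$-cycle $y$ and a bounded cocycle $c$ on $V$ such that $y-z\in \Cl_m(\partial V)$ and $c(y)=1$.
\end{lemma}
\begin{proof}
Since $\Hl_{m-1}(\partial V)=0$, we have $\partial z=\partial u$ for some $u\in\Cl_m(\partial V)$. Take $y=z-u$, and let $c$ be a bounded cocycle that vanishes on $\partial V$ and satisfies $c(z)=1$.
\end{proof}

\subsection*{Chains on $\G$-sets}
For a countable set $S$, let $C_n(S)=\Lambda^{n+1}\R[S]$ be the space of finite alternating chains. It is spanned by the simplices $[x_0,\ldots,x_n]$, and we give it the $\ell^1$-norm in which each simplex with distinct vertices has norm one. The bracket is multilinear and alternating, and $\|[m_0,\ldots,m_n]\|_1\leq\prod_i\|m_i\|_1$ for $m_i\in\R[S]$.

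Let $\prob(S)\subseteq\R[S]$ be the set of finitely supported probability measures. If all the $m_i$ lie in $\prob(S)$, then the usual formula for $\partial[m_0,\ldots,m_n]$ holds. Subtracting one entry from another also gives
\begin{equation}\label{close:eq}
\|[m_0,\ldots,m_n]\|_1\leq \|m_i-m_j\|_1\qquad (i\neq j)\ .
\end{equation}
We write $[x,a]$ for the cone with apex $x$ over a chain $a$. In positive degrees, $\partial[x,a]=a-[x,\partial a]$.

If $\G$ acts on $S$, we denote by $\Cl_*(\G,S)$ the completion of the complex of coinvariants $C_*(S)_\G$. Its dual is the complex of bounded invariant alternating cochains on $S$. When the stabilizers are amenable, an orbit map $\G\to S$ identifies $\Hl_*(\G)$ isometrically with the homology of $\Cl_*(\G,S)$. Indeed, the dual statement is~\cite[Theorem 7.5.3]{Monod}, and isometric isomorphisms pass from bounded cohomology to $\ell^1$-homology by~\cite[Theorem 1.1]{Loeh}. For $S=\G$, the finite chains $C_*(\G)_\G$ compute $H_*(\G)$, and their inclusion induces $\iota_*$.

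When $S$ carries an invariant metric, we say that a finite or infinite chain has \emph{mesh at most $D$} if all its simplices have diameter at most $D$.

\subsection*{Prisms}
A map $f\colon S\to\prob(S)$ induces the chain map $[x_0,\ldots,x_n]\mapsto[fx_0,\ldots,fx_n]$, which we still call $f$. For two such maps we set
$$
P_{f,g}[x_0,\ldots,x_n]=\frac{1}{(n+1)!}\sum_{\tau\in\mathfrak S_{n+1}}\sgn(\tau)\sum_{i=0}^n(-1)^i
[fx_{\tau(0)},\ldots,fx_{\tau(i)},gx_{\tau(i)},\ldots,gx_{\tau(n)}]\ .
$$
This is the usual prism operator precomposed with alternation, so
$$
\partial P_{f,g}+P_{f,g}\partial=g-f\ .
$$
Its norm in degree $n$ is at most $n+1$, and it kills every simplex on whose vertices $f$ and $g$ agree. Prisms show in particular that the identification above does not depend on the orbit map.

\section{Convergent bicombings}\label{bicombing:sec}
Let $(S,d)$ be a countable metric space on which $\G$ acts by isometries, and let
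$$
(y|z)_x=\tfrac12\big(d(x,y)+d(x,z)-d(y,z)\big)
$$
be the Gromov product. Recall that $(y|z)_x+(x|z)_y=d(x,y)$ and that $0\leq (x|z)_y\leq d(y,z)$.

\begin{defn}
A \emph{convergent bicombing} with constant $K>0$ assigns $\G$-equivariantly to each pair $x,y\in S$ a Borel map $\mu_{xy}\colon\R\to\prob(S)$, whose values are supported in a finite set depending on $x$ and $y$, so that:
\begin{enumerate}
\item[(B1)] $\mu_{xy}(s)=x$ for $s\leq 0$, and $\mu_{yx}(s)=\mu_{xy}(d(x,y)-s)$ for every $s$;
\item[(B2)] if $p\in\supp\mu_{xy}(s)$ and $q\in\supp\mu_{xy}(t)$, then $d(p,q)\leq|s-t|+K$;
\item[(B3)] for all $x,y,z\in S$,
$$
\int_{-\infty}^{(y|z)_x}\|\mu_{xy}(s)-\mu_{xz}(s)\|_1\,ds\leq K\ .
$$
\end{enumerate}
\end{defn}
Note that $\mu_{xy}(s)=y$ for $s\geq d(x,y)$.

\begin{lemma}\label{fellow:lemma}
If $p\in\supp\mu_{xy}(s)$ and $q\in\supp\mu_{xz}(t)$, then
$$
d(p,q)\leq|s-t|+2d(y,z)+5K\ .
$$
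\end{lemma}
\begin{proof}
By (B2), it suffices to prove that $d(p,q)\leq 2d(y,z)+4K$ when $s=t$. Let $w=(y|z)_x$. Both $\mu_{xy}$ and $\mu_{xz}$ are constant from time $w+d(y,z)$ on, so we may assume that $s\leq w+d(y,z)$. Put $u=\min\{s,w\}$. Probability measures with disjoint supports are at distance $2$. Hence, by (B3), there is $s'\in[u-K,u]$ such that the supports of $\mu_{xy}(s')$ and $\mu_{xz}(s')$ share a point. By (B2), this point lies within $d(y,z)+2K$ of both $p$ and $q$.
\end{proof}

\subsection*{Trees}
Let $\G$ act on a countable simplicial tree, not necessarily locally finite, and let $S$ be the set of midpoints of its edges.

\begin{lemma}\label{tree:lemma}
The space $S$ has a convergent bicombing.
\end{lemma}
\begin{proof}
Let $x=e_0,e_1,\ldots,e_k=y$ be the midpoints met by the geodesic from $x$ to $y$. Set $\mu_{xy}(i)=e_i$, interpolate affinely, and extend by constants. The paths $\mu_{xy}$ and $\mu_{xz}$ coincide up to time $(y|z)_x-1/2$, so all the conditions hold with $K=2$.
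\end{proof}

\subsection*{Strongly hyperbolic spaces}
Following Nica and \v Spakula~\cite{NS}, a metric space is \emph{strongly hyperbolic} if there is $\varepsilon>0$ such that
\begin{equation}\label{strong:eq}
e^{-\varepsilon(p|y)_x}\leq e^{-\varepsilon(p|z)_x}+e^{-\varepsilon(y|z)_x}
\end{equation}
for all points $x,y,z,p$. This implies the four-point condition
\begin{equation}\label{four:eq}
d(p,q)+d(x,y)\leq\max\{d(x,p)+d(y,q),\ d(x,q)+d(y,p)\}+2\delta_0
\end{equation}
with $\delta_0=\varepsilon^{-1}\log 2$.

\begin{prop}\label{strong:prop}
Suppose that $S$ is strongly hyperbolic and has finite balls. Suppose also that there are $r>0$ and a $\G$-invariant measure $\nu$ on $S$ such that:
\begin{enumerate}
\item for all $x,y\in S$ and $s\in[0,d(x,y)]$, some $o\in S$ satisfies $d(x,o)\leq s+r$ and $d(o,y)\leq d(x,y)-s+r$;
\item $\inf_{o}\nu(B(o,r))>0$, and $\sup_o\nu(B(o,t))<\infty$ for every $t$.
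\end{enumerate}
Then $S$ has a convergent bicombing.
\end{prop}
\begin{proof}
Put $L=2r+1$. For $0\leq s\leq d(x,y)$ and $p\in S$, let
$$
\lambda^s_{xy}(p)=\max\{d(x,p)-s,\ d(p,y)-d(x,y)+s\}\ ,\qquad
a^s_{xy}(p)=\max\{L-\lambda^s_{xy}(p),0\}\,\nu(p)\ .
$$
If $o$ is as in (1), then $a^s_{xy}\geq\nu$ on $B(o,r)$. Thus the total mass of $a^s_{xy}$ is bounded below by a positive constant. We define $\mu_{xy}(s)=a^s_{xy}/\|a^s_{xy}\|_1$ for $0<s<d(x,y)$, and we let $\mu_{xy}(s)$ be $x$ for $s\leq 0$ and $y$ for $s\geq d(x,y)$. Equivariance and (B1) are clear.

If $\lambda^s_{xy}(p)\leq L$ and $\lambda^t_{xy}(q)\leq L$, then~\eqref{four:eq} gives $d(p,q)\leq|s-t|+2L+2\delta_0$. This applies also to the endpoints, because $\lambda^0_{xy}(x)=\lambda^{d(x,y)}_{xy}(y)=0$. So (B2) holds. It follows from (2) that the sets $\{\lambda^s_{xy}\leq L\}$ have uniformly bounded measure.

To prove (B3), let $0<s<w=(y|z)_x$, and let $p$ lie in the support of $a^s_{xy}$ or of $a^s_{xz}$. Then $d(x,p)\leq s+L$, so $(p|y)_x$ and $(p|z)_x$ are both at most $s+L$. By~\eqref{strong:eq},
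$$
\big|e^{-\varepsilon(p|y)_x}-e^{-\varepsilon(p|z)_x}\big|\leq e^{-\varepsilon w}\ .
$$
The mean value theorem now yields
$$
|\lambda^s_{xy}(p)-\lambda^s_{xz}(p)|\leq 2\,\big|(p|y)_x-(p|z)_x\big|\leq 2\varepsilon^{-1}e^{\varepsilon(s+L-w)}\ .
$$
Summing over $p$ with respect to $\nu$ and normalizing, we get $\|\mu_{xy}(s)-\mu_{xz}(s)\|_1\leq Ce^{-\varepsilon(w-s)}$, where $C$ does not depend on $x,y,z,s$. The integral in (B3) is therefore at most $C/\varepsilon$.
\end{proof}

\begin{cor}\label{green:cor}
A non-elementary hyperbolic group has a left-invariant metric with finite balls that admits a convergent bicombing.
\end{cor}
\begin{proof}
Take the Green metric of a symmetric random walk supported on a finite generating set. It is left-invariant, quasi-isometric to a word metric, and roughly geodesic, which gives condition (1); see~\cite{BHM}. It is strongly hyperbolic by~\cite{NS}. Proposition~\ref{strong:prop} applies with the counting measure.
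\end{proof}

\section{Subdivision of chains}\label{subdivision:sec}
In this section $S$ has a convergent bicombing $\mu$ with constant $K$, and $R\geq K$ is a real parameter. Our goal is the following:

\begin{thm}\label{subdivision:thm}
There are equivariant chain maps $\phi_R\colon C_*(S)\to C_*(S)$, and constants $A_n,D_n$ depending only on $n$, such that for every $n$-simplex $\sigma$:
\begin{enumerate}
\item $\phi_R(\sigma)$ has mesh at most $D_nR$;
\item $\|\phi_R(\sigma)\|_1\leq A_n$, provided that $n\geq 2$;
\item $\|\phi_R(\sigma)-\sigma\|_1\to 0$ as $R\to\infty$.
\end{enumerate}
\end{thm}

All the chain-valued integrands below are bounded, have compact support, and take values in a finite-dimensional space.

\subsection*{Edges}
Let $\phi_R$ be the identity in degree zero, and set
$$
\phi_R[x,y]=\frac1R\int_\R[\mu_{xy}(s),\mu_{xy}(s+R)]\,ds\ .
$$
Write $\ell=d(x,y)$. The integrand vanishes outside $[-R,\ell]$. By (B1), the substitution $s\mapsto\ell-R-s$ shows that $\phi_R[y,x]=-\phi_R[x,y]$, so $\phi_R$ is well defined. Moreover,
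$$
\partial\phi_R[x,y]=\frac1R\int_\ell^{\ell+R}\mu_{xy}(s)\,ds-\frac1R\int_{-R}^0\mu_{xy}(s)\,ds=y-x\ .
$$
By (B2), the mesh of $\phi_R[x,y]$ is at most $R+K\leq 2R$. If $R\geq\ell$, the integrand equals $[x,y]$ on $[\ell-R,0]$, so that
\begin{equation}\label{edge:eq}
\|\phi_R[x,y]-[x,y]\|_1\leq 3\ell/R\ .
\end{equation}
In general $\phi_R$ is unbounded in degree one. It is, however, bounded on boundaries of triangles, uniformly in $R$.

\begin{lemma}\label{triangle:lemma}
For all $x,y,z\in S$ we have $\|\phi_R\partial[x,y,z]\|_1\leq 9$.
\end{lemma}
\begin{proof}
Put $w_x=(y|z)_x$, and define $w_y,w_z$ likewise. For an ordered pair of vertices of the triangle, say $(x,y)$, let
$$
I_{xy}=\frac1R\int_{-\infty}^{w_x-R}[\mu_{xy}(s),\mu_{xy}(s+R)]\,ds\ .
$$
Split the integral defining $\phi_R[x,y]$ at $w_x-R$ and at $w_x$. The first part is $I_{xy}$, and the second has norm at most $1$. Since $w_x+w_y=\ell$, the substitution $s\mapsto\ell-R-s$ turns the third part into $-I_{yx}$. Hence $\phi_R([x,y]+[y,z]+[z,x])$ differs from
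$$
(I_{xy}-I_{xz})+(I_{yz}-I_{yx})+(I_{zx}-I_{zy})
$$
by a chain of norm at most $3$. By bilinearity and (B3), each of these three differences has norm at most $2K/R\leq 2$.
\end{proof}

\subsection*{Cones}
Fix $x\in S$, and define $\pi_s\colon S\to\prob(S)$ by $\pi_s(y)=\mu_{xy}(s)$. For a simplex $\tau$ we set
$$
h_{x,R}(\tau)=\frac1R\int_\R P_{\pi_s,\pi_{s+R}}(\tau)\,ds\ .
$$

\begin{lemma}\label{cone:lemma}
Let $n\geq 1$ and let $a\in C_n(S)$ have mesh at most $D$. Then:
\begin{enumerate}
\item $\partial h_{x,R}(a)+h_{x,R}(\partial a)=a$;
\item $h_{x,R}(a)$ has mesh at most $2D+6R$;
\item $\|h_{x,R}(a)\|_1\leq(n+1)^3(1+D/R)\,\|a\|_1$;
\item $h_{x,R}(a)\to[x,a]$ as $R\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $a$ is a simplex $\tau=[y_0,\ldots,y_n]$. Let $\ell=\max_i d(x,y_i)$. The integrand vanishes outside $[-R,\ell]$. Also, $\pi_s\tau=\tau$ for $s\geq\ell$, and $\pi_s\tau=[x,\ldots,x]=0$ for $s\leq 0$. So the left-hand side of (1) equals
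$$
\frac1R\int_{-R}^{\ell}(\pi_{s+R}\tau-\pi_s\tau)\,ds=\tau\ .
$$
Claim (2) follows from Lemma~\ref{fellow:lemma}. If $R\geq\ell$, the integrand equals $[x,\tau]$ on $[\ell-R,0]$. The rest of $[-R,\ell]$ has length $2\ell$, and this gives (4).

It remains to prove (3). Let
$$
\eta(s)=\sum_{i<j}\|\pi_s(y_i)-\pi_s(y_j)\|_1\ .
$$
Since $(y_i|y_j)_x\geq d(x,y_i)-D\geq\ell-2D$, condition (B3) gives
$$
\int_{-\infty}^{\ell-2D}\eta(s)\,ds\leq\frac{n(n+1)}2K\ .
$$
Each bracket in $P_{\pi_s,\pi_{s+R}}(\tau)$ has $n+2\geq 3$ entries. Two of them are therefore of the form $\pi_t(y_i)$ and $\pi_t(y_j)$, with $i\neq j$ and the same $t\in\{s,s+R\}$. By~\eqref{close:eq},
$$
\|P_{\pi_s,\pi_{s+R}}(\tau)\|_1\leq(n+1)\big(\eta(s)+\eta(s+R)\big)\ .
$$
We use this estimate for $s\leq\ell-2D-R$, and the trivial bound $n+1$ on $[\ell-2D-R,\ell]$. The result is
$$
\|h_{x,R}(\tau)\|_1\leq n(n+1)^2\frac KR+(n+1)\Big(1+\frac{2D}R\Big)\leq(n+1)^3\Big(1+\frac DR\Big)\ .\qedhere
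$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{subdivision:thm}]
Degrees zero and one have been dealt with, and $D_1=2$. For $n\geq 2$ and $\sigma=[x_0,\ldots,x_n]$, define inductively
$$
\phi_R(\sigma)=\frac1{n+1}\sum_{i=0}^n h_{x_i,R}\big(\phi_R(\partial\sigma)\big)\ .
$$
This expression is alternating and equivariant. The chain $\phi_R(\partial\sigma)$ is a cycle of positive degree, so $\partial\phi_R(\sigma)=\phi_R(\partial\sigma)$ by Lemma~\ref{cone:lemma}(1). By Lemma~\ref{cone:lemma}(2) we may take $D_n=2D_{n-1}+6$, and Lemma~\ref{cone:lemma}(3) gives
$$
\|\phi_R(\sigma)\|_1\leq n^3(1+D_{n-1})\,\|\phi_R(\partial\sigma)\|_1\ .
$$
The last factor is at most $9$ if $n=2$, by Lemma~\ref{triangle:lemma}, and at most $(n+1)A_{n-1}$ if $n\geq 3$. This proves (1) and (2).

For (3), write $\phi_R(\partial\sigma)=\partial\sigma+e_R$. By~\eqref{edge:eq} or by induction, $\|e_R\|_1\to 0$. For large $R$ the mesh of $e_R$ is at most $D_{n-1}R$, so $h_{x_i,R}(e_R)\to 0$ by Lemma~\ref{cone:lemma}(3). Finally, $h_{x_i,R}(\partial\sigma)$ tends to $[x_i,\partial\sigma]$, which equals $\sigma$ because $[x_i,\sigma]=0$.
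\end{proof}

\begin{cor}\label{dense:cor}
For $n\geq 3$, every cycle in $\Cl_n(\G,S)$ is a limit of cycles with finite mesh.
\end{cor}
\begin{proof}
In degrees at least two, $\phi_R$ induces bounded operators on $\Cl_*(\G,S)$. They are bounded uniformly in $R$, and they converge to the identity on the dense subspace of finite chains. Hence $\phi_R(z)\to z$ for every $z\in\Cl_n(\G,S)$, and $\phi_R(z)$ has mesh at most $D_nR$. Since $n-1\geq 2$, the identity $\partial\phi_R=\phi_R\partial$ extends by continuity to $\Cl_n(\G,S)$. So $\phi_R(z)$ is a cycle whenever $z$ is.
\end{proof}

\section{Proof of Theorems~\ref{main:thm}, \ref{graph:thm} and~\ref{manifold:thm}}

\subsection*{Hyperbolic groups}
\begin{proof}[Proof of Theorem~\ref{main:thm}]
If $\G$ is elementary, then $H_n(\G)$ and $\Hr_n(\G)$ are both zero. Otherwise, let $S=\G$ with the metric of Corollary~\ref{green:cor}. There are only finitely many orbits of simplices of diameter at most $D$, so a chain of finite mesh in $\Cl_n(\G,S)$ is a finite chain. By Corollary~\ref{dense:cor}, the image of $\overline\iota_n$ is dense. It is also closed, because $H_n(\G)$ is finite-dimensional. Together with Theorem~\ref{classical}, this shows that $\overline\iota_n$ is an isometric isomorphism.

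It follows that every $\ell^1$-cycle of the bar complex is the sum of a finite cycle and a limit of boundaries. As the boundary of an $\ell^1$-chain is a limit of boundaries of finite chains, finite cycles are dense. Free groups of infinite rank are covered by Theorem~\ref{graph:thm}, and the surface groups that are not hyperbolic are amenable.
\end{proof}

\subsection*{Graphs of groups}
\begin{proof}[Proof of Theorem~\ref{graph:thm}]
We may assume that the Bass--Serre tree $T$ has at least one edge. Let $S$ be its set of edges, identified with their midpoints, and let $S_v$ be the set of edges at a vertex $v$ of $T$. Since edge stabilizers are amenable, $\Cl_*(\G,S)$ and $\Cl_*(\G_v,S_v)$ compute the $\ell^1$-homology of $\G$ and of the stabilizer $\G_v$.

Two distinct edges lie in at most one $S_v$. Hence, in positive degrees, the closed span $L_*\subseteq\Cl_*(\G,S)$ of the simplices contained in some $S_v$ is the $\ell^1$-direct sum of the complexes $\Cl_*(\G_v,S_v)$, over a set of representatives for the orbits of vertices. Taking cycles, and taking the closure of the boundaries, both commute with $\ell^1$-direct sums. So we must show that the inclusion $j$ of $L_*$ induces an isometric isomorphism on reduced homology in degree $n\geq 3$.

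We use the retraction of~\cite{BBFIPP}. Let $p_v\colon S\to S_v$ send $e$ to the first edge of the path from $v$ to the midpoint of $e$. Let $r$ be the identity in degree zero, and let $r=\sum_v p_v$ in positive degrees, the sum being over all vertices of $T$. If $e_0,\ldots,e_k$ are the consecutive edges of a geodesic, then $r[e_0,e_k]=\sum_i[e_i,e_{i+1}]$. On a simplex of degree at least two, $p_v$ vanishes unless $v$ is the median of its first three vertices. Thus $r$ is an equivariant chain map, of norm at most one in degrees at least two, where it is a retraction onto $L_*$. It follows that $j$ induces an isometric embedding of Banach spaces on reduced homology in degree $n\geq 3$. It remains to see that its image is dense.

Define $k=0$ in degree zero and, for $\sigma=[e_0,\ldots,e_q]$ with $q\geq 1$,
$$
k(\sigma)=\frac1{q+1}\sum_{i=0}^q\big[e_i,\ \sigma-r(\sigma)-k(\partial\sigma)\big]\ .
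$$
By induction, $k$ is equivariant, $\partial k+k\partial=\mathrm{id}-r$, and $\|k(\sigma)\|_1$ is bounded in terms of $q$ and the diameter of $\sigma$. So $k$ extends continuously to the $\ell^1$-chains of mesh at most $D$, for each $D$. A cycle $z$ of finite mesh therefore satisfies $z-r(z)=\partial k(z)$, and its class comes from $L_*$. Such cycles are dense by Lemma~\ref{tree:lemma} and Corollary~\ref{dense:cor}.
\end{proof}

\subsection*{Negatively curved manifolds}
\begin{proof}[Proof of Theorem~\ref{manifold:thm}(1)]
Rescale so that the curvature is at most $-1$. Let $X$ be the universal cover of $M$, let $\G=\pi_1(M)$, and let $S\subseteq X$ be the preimage of a maximal $1$-separated subset of $M$. Then $\G$ acts freely on $S$, and $S$ has finite balls. Choose an equivariant Borel map $\rho\colon X\to S$ that moves points by at most $1$, and put $\nu=\rho_*\vol$. The space $S$ is strongly hyperbolic, because CAT$(-1)$ spaces are~\cite{NS}. Balls of a given radius in $X$ have volume between two positive constants. Hence Proposition~\ref{strong:prop} applies with $r=2$, and cycles of finite mesh are dense in degrees at least three.

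We evaluate cocycles on such cycles by means of Whitney forms. Fix a smooth function $\chi\colon\R\to[0,1]$ supported in $[-1,1]$ with $\chi(0)=1$. For $x\in X$, let $\kappa(x)\in\prob(S)$ be the image under $\rho$ of the probability measure proportional to $\chi(d(x,\cdot)^2)\vol$. The map $\kappa$ is equivariant, it is locally a smooth map into a finite-dimensional simplex, and its differential is uniformly bounded in the $\ell^1$-norm.

Let $c$ be a bounded invariant alternating $n$-cocycle on $S$, with $n\geq m$. The formula
$$
(\omega_c)_\xi(v_1,\ldots,v_n)=n!\,c([\xi,v_1,\ldots,v_n])
$$
defines a bounded closed form on $\prob(S)$, whose integral over the affine simplex spanned by $x_0,\ldots,x_n$ is $c([x_0,\ldots,x_n])$. Its pull-back $\kappa^*\omega_c$ descends to a bounded $n$-form $\omega$ on $M$.

For a tuple $\sigma=(x_0,\ldots,x_q)$ in $S$, let $\str\sigma\colon\Delta^q\to X$ be the straight simplex obtained by geodesic coning. By convexity of the distance, its Lipschitz constant is bounded in terms of $q$ and the diameter of $\sigma$. The same is then true of
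$$
G_\sigma\colon[0,1]\times\Delta^q\to\prob(S)\ ,\qquad G_\sigma(u,t)=(1-u)\sum_i t_ix_i+u\,\kappa(\str\sigma(t))\ .
$$
These homotopies are equivariant and compatible with faces. Set $b(\tau)=\int G_\tau^*\omega_c$ for tuples $\tau$ of degree $n-1$. Stokes' theorem gives $\int_{\str\sigma}\kappa^*\omega_c-c(\sigma)=b(\partial\sigma)$ for tuples $\sigma$ of degree $n$. We average this identity, with signs, over the orderings of the vertices. Since $b$ is bounded on tuples of bounded diameter, every cycle $z\in\Cl_n(\G,S)$ of finite mesh satisfies
\begin{equation}\label{derham:eq}
c(z)=\int_{\str z}\omega\ .
\end{equation}

If $n>m$, then $\omega=0$. So $z$ has zero seminorm, and $\Hr_n(M)=0$ by density. If $n=m$, then $\str z$ is a closed top-dimensional current of finite mass on $M$. By the constancy theorem, it is zero unless $M$ is orientable of finite volume, and in that case it is a multiple of the current $[M]$. By~\eqref{derham:eq}, the class of $z$ in $\Hr_m(M)$ depends only on this current. By density, $\Hr_m(M)$ is zero in the first case and at most one-dimensional in the second.

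In the second case, $M$ is the interior of a compact manifold $V$ whose boundary components, if any, have virtually nilpotent fundamental groups~\cite{BGS}. Moreover $\|V,\partial V\|>0$~\cite{Gro,KK}. So $\Hr_m(M)\neq 0$ by Lemma~\ref{cusp:lemma}.
\end{proof}

\subsection*{Three-manifolds}
\begin{proof}[Proof of Theorem~\ref{manifold:thm}(2)]
Let $n\geq 3$. Apply Theorem~\ref{graph:thm} first to the prime decomposition of $M$, and then to the torus decompositions of the prime factors. By geometrization, $\Hr_n(M)$ is the direct sum of the spaces $\Hr_n(\pi_1(N))$, where each piece $N$ is either Seifert fibered or hyperbolic of finite volume.

The fundamental group of a Seifert piece maps onto a $2$-orbifold group with cyclic kernel. This orbifold group is either amenable, or hyperbolic with no real homology above degree two. So Seifert pieces contribute nothing, by Theorem~\ref{main:thm}. By part (1), each hyperbolic piece contributes one dimension if $n=3$, and nothing if $n\geq 4$.
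\end{proof}

\section{Proof of Theorems~\ref{zero:thm} and~\ref{product:thm}}
We need two results of Monod and Zhou.

\begin{thm}[{\cite[Theorems B and D]{MZ}}]\label{MZ:thm}
The space $H^n_b(F_2)$ is non-zero for every $n\geq 2$. Every group epimorphism induces an injective map in bounded cohomology, in every degree.
\end{thm}

\subsection*{Classes with zero seminorm}
Let $EH^n_b(G)$ be the kernel of the comparison map $H^n_b(G)\to H^n(G)$. The following seminorm on $EH^n_b(G)$, which may take the value $\infty$, was introduced in~\cite{FFPS}:
$$
\|\alpha\|_{\infty,0}=\sup_{E}\ \inf\big\{\|\delta f\|_\infty\ \big|\ [\delta f]=\alpha,\ f|_{E^n}=0\big\}\ .
$$
Here $E$ ranges over the finite subsets of $G$, and $f$ over the invariant, possibly unbounded, homogeneous $(n-1)$-cochains with bounded coboundary. Clearly $\|\alpha\|_\infty\leq\|\alpha\|_{\infty,0}$.

\begin{thm}[{\cite[Theorem 4]{FFPS}}]\label{FFPS:thm}
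Let $G$ be hyperbolically embedded in $\G$, let $n\geq 2$, and suppose that $H^{n-1}(G)$ is finite-dimensional. Then there is a constant $k$ such that each $\alpha\in EH^n_b(G)$ is the restriction of some $\beta\in EH^n_b(\G)$ with $\|\beta\|_{\infty,0}\leq k\|\alpha\|_{\infty,0}$.
\end{thm}

Subdivision shows that for hyperbolic groups the two seminorms are equivalent.

\begin{prop}\label{equivalent:prop}
Let $G$ be a non-elementary hyperbolic group and let $n\geq 3$. Then $\|\alpha\|_{\infty,0}\leq(1+A_n)\|\alpha\|_\infty$ for every $\alpha\in EH^n_b(G)$.
\end{prop}
\begin{proof}
Let $c$ be an alternating bounded cocycle representing $\alpha$, and write $c=\delta b$ with $b$ invariant and alternating. Let $\phi_R$ be given by Corollary~\ref{green:cor} and Theorem~\ref{subdivision:thm}. In degree $n-1\geq 2$ the map $\phi_R$ is bounded, and its image involves finitely many orbits of simplices. So $b\circ\phi_R$ is a bounded cochain. The cochain $f_R=b-b\circ\phi_R$ therefore satisfies
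$$
[\delta f_R]=\alpha\ ,\qquad\|\delta f_R\|_\infty=\|c-c\circ\phi_R\|_\infty\leq(1+A_n)\|c\|_\infty\ ,
$$
and $f_R\to 0$ pointwise. Given a finite set $E$, redefine $f_R$ to be zero on the finitely many orbits that meet $E^n$. This changes $f_R$ by a bounded invariant cochain whose norm tends to zero as $R\to\infty$. Hence $\|\alpha\|_{\infty,0}\leq(1+A_n)\|c\|_\infty$, and we take the infimum over $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{zero:thm}]
The group $\G$ contains a hyperbolically embedded subgroup $G$ that is the product of $F_2$ and a finite group~\cite{DGO,Osin}. We claim that $N^n(G)\neq 0$. Otherwise, the coboundary map from bounded $(n-1)$-cochains to bounded $n$-cochains has closed range. By the closed range theorem, this range is the annihilator of the space of $\ell^1$-cycles of degree $n$. Theorem~\ref{main:thm} gives $\Hr_n(G)=0$, so every bounded $n$-cocycle lies in this annihilator. Thus $H^n_b(F_2)\cong H^n_b(G)=0$, contradicting Theorem~\ref{MZ:thm}.

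Take a non-zero $\alpha\in N^n(G)$. It lies in $EH^n_b(G)$ because $H^n(G)=0$, and $\|\alpha\|_{\infty,0}=0$ by Proposition~\ref{equivalent:prop}. Theorem~\ref{FFPS:thm} extends $\alpha$ to a non-zero element of $N^n(\G)$.

So the bounded coboundaries of $\G$ in degree $n$ do not form a closed subspace. A bounded operator between Banach spaces whose range has finite codimension in its closure has closed range. Hence $N^n(\G)$ is infinite-dimensional. By the closed range theorem again, $\partial\colon\Cl_n(\G)\to\Cl_{n-1}(\G)$ does not have closed range (compare~\cite[Theorem 2.3]{MM}). This is the second assertion.
\end{proof}

\subsection*{The product of two surfaces}
\begin{proof}[Proof of Theorem~\ref{product:thm}]
The boundary $\partial W=(\Sigma_1\times\partial\Sigma_2)\cup(\partial\Sigma_1\times\Sigma_2)$ is a connected graph manifold. By Theorem~\ref{manifold:thm}(2),
\begin{equation}\label{graph:eq}
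\Hr_3(\partial W)=\Hr_4(\partial W)=0\ .
\end{equation}
Let $z_i$ be a relative fundamental cycle of $\Sigma_i$, so that $z=z_1\times z_2$ is a relative fundamental cycle of $W$.

Let $c$ be a bounded $4$-cocycle on $W$ that vanishes on $\partial W$. The map $\pi_1(\partial W)\to\pi_1(W)$ is onto. By Theorem~\ref{MZ:thm}, we have $c=\delta b$ for a bounded cochain $b$ on $W$. The restriction of $b$ to $\partial W$ is a bounded cocycle, so $c(z)=b(\partial z)=0$ by~\eqref{graph:eq}. Thus $\|W,\partial W\|=0$.

Since $\|\Sigma_i,\partial\Sigma_i\|=-2\chi(\Sigma_i)>0$, Lemma~\ref{cusp:lemma} provides $\ell^1$-cycles $y_i$ and bounded cocycles $c_i$ on $\Sigma_i$ with $y_i-z_i\in\Cl_2(\partial\Sigma_i)$ and $c_i(y_i)=1$. Cross products extend to $\ell^1$-chains and bounded cochains, and they are compatible with the evaluation of cocycles on cycles~\cite[Section 2]{Loeh2}. Therefore $y=y_1\times y_2$ is an $\ell^1$-cycle on $W$ such that
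$$
y-z\in\Cl_4(\partial W)\ ,\qquad (c_1\times c_2)(y)=1\ .
$$
Suppose that $z$ is trivial in $\Hl_4(W,\partial W)$. Then $y=\partial e+w$ for some $e\in\Cl_5(W)$ and $w\in\Cl_4(\partial W)$. The chain $w$ is a cycle, and its class has zero seminorm by~\eqref{graph:eq}. Hence $(c_1\times c_2)(y)=0$, a contradiction.
\end{proof}

\begin{rem}
The theorem of Frigerio recalled in the introduction does not extend to arbitrary $\ell^1$-classes, even at the level of seminorms. Indeed, $W$ is homotopy equivalent to a $2$-complex, so it has an amenable open cover of multiplicity three, and yet $\Hr_4(W)\neq 0$. The vanishing in Theorem~\ref{main:thm} is thus due to negative curvature, and not only to dimension. The same example shows that the second part of Theorem~\ref{MZ:thm} has no homological counterpart: the epimorphism $F_4\to F_2\times F_2$ induces the zero map on $\Hr_4$, whose target is non-zero.
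\end{rem}

\begin{thebibliography}{BBF+14}

\bibitem[BGS85]{BGS} W.~Ballmann, M.~Gromov, and V.~Schroeder, \emph{Manifolds of nonpositive curvature}, Progr. Math., vol.~61, Birkh\"auser, 1985.

\bibitem[BHM11]{BHM} S.~Blach\`ere, P.~Ha\"issinsky, and P.~Mathieu, \emph{Harmonic measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{44} (2011).

\bibitem[BBF+14]{BBFIPP} M.~Bucher, M.~Burger, R.~Frigerio, A.~Iozzi, C.~Pagliantini, and M.~B. Pozzetti, \emph{Isometric embeddings in bounded cohomology}, J. Topol. Anal. \textbf{6} (2014).

\bibitem[DGO17]{DGO} F.~Dahmani, V.~Guirardel, and D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017), no.~1156.

\bibitem[FFPS19]{FFPS} F.~Franceschini, R.~Frigerio, M.~B. Pozzetti, and A.~Sisto, \emph{The zero norm subspace of bounded cohomology of acylindrically hyperbolic groups}, Comment. Math. Helv. \textbf{94} (2019), arXiv:1703.03752.

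\bibitem[Fri19]{Fri} R.~Frigerio, \emph{Amenable covers and $\ell^1$-invisibility}, arXiv preprint, 2019.

\bibitem[Gro82]{Gro} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{56} (1982), 5--99.

\bibitem[KK15]{KK} S.~Kim and T.~Kuessner, \emph{Simplicial volume of compact manifolds with amenable boundary}, J. Topol. Anal. \textbf{7} (2015), arXiv:1205.1375.

\bibitem[L\"oh08]{Loeh} C.~L\"oh, \emph{Isomorphisms in $\ell^1$-homology}, M\"unster J. Math. \textbf{1} (2008), arXiv:math/0612589.

\bibitem[L\"oh17]{Loeh2} C.~L\"oh, \emph{A note on bounded-cohomological dimension of discrete groups}, J. Math. Soc. Japan \textbf{69} (2017), arXiv:1504.05760.

\bibitem[LMR22]{LMR} C.~L\"oh, M.~Moraschini, and G.~Raptis, \emph{On the simplicial volume and the Euler characteristic of (aspherical) manifolds}, Res. Math. Sci. \textbf{9} (2022), arXiv:2109.08115.

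\bibitem[MM85]{MM} S.~Matsumoto and S.~Morita, \emph{Bounded cohomology of certain groups of homeomorphisms}, Proc. Amer. Math. Soc. \textbf{94} (1985), 539--544.

\bibitem[Min01]{Min} I.~Mineyev, \emph{Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. \textbf{11} (2001), 807--839.

\bibitem[Mit84]{Mit} Y.~Mitsumatsu, \emph{Bounded cohomology and $l^1$-homology of surfaces}, Topology \textbf{23} (1984), 465--471.

\bibitem[Mon01]{Monod} N.~Monod, \emph{Continuous bounded cohomology of locally compact groups}, Lecture Notes in Math., vol.~1758, Springer, 2001.

\bibitem[MZ26]{MZ} N.~Monod and Z.~Zhou, \emph{Johnson's dimension problem, bounded cohomology of free groups, and a convex splitting}, arXiv:2612.34396.

\bibitem[N\v S16]{NS} B.~Nica and J.~\v Spakula, \emph{Strong hyperbolicity}, Groups Geom. Dyn. \textbf{10} (2016), 951--964.

\bibitem[Osi16]{Osin} D.~Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. \textbf{368} (2016), 851--888.

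\bibitem[Som97]{Soma1} T.~Soma, \emph{The zero-norm subspace of bounded cohomology}, Comment. Math. Helv. \textbf{72} (1997), 582--592.

\bibitem[Som98]{Soma2} T.~Soma, \emph{Existence of non-Banach bounded cohomology}, Topology \textbf{37} (1998), 179--193.

\end{thebibliography}

\end{document}
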